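\documentclass[10pt]{article}
\usepackage{amsmath, amssymb, amsthm, fullpage, times}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\brho}{\bar{\rho}}
\newcommand{\bG}{\overline{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}[4]{\bigl(\begin{smallmatrix} #1 & #2\\ #3 & #4 \end{smallmatrix}\bigr)}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
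\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\title{On the construction of non-CM newforms with prescribed inner twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The inner twists of a non-CM newform with trivial character form a finite group of quadratic Dirichlet characters. Let $\Xi$ be any finite group of quadratic characters of odd conductor, and let $k \geq 2$ be even. We construct infinitely many non-CM newforms of weight $k$ and trivial character whose group of inner twists is exactly $\Xi$. In particular the number of inner twists is unbounded, and every multiquadratic field unramified at $2$ is the endomorphism field of a non-CM simple factor of some $J_0(N)$. The problem of constructing forms with inner twists a priori was raised by Ribet in 1980. The proof extends the lifting methods of Ramakrishna and of Fakhruddin, Khare and Patrikis to the prime $2$, for representations that carry a prescribed symmetry.
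\end{abstract}

\section{Introduction}
A newform $f$ has an inner twist by a Dirichlet character $\eta$ if $f \otimes \eta$ is a Galois conjugate of $f$. When $f$ does not have CM, its inner twists govern the endomorphism algebra of the associated motive and the size of the images of its Galois representations, by work of Ribet \cite{Ri} and Momose \cite{Mo}. A non-trivial Nebentypus always produces an inner twist, through complex conjugation. For trivial Nebentypus there is no such mechanism. Every twist character is then quadratic, so the inner twists form an elementary abelian $2$-group $\Xi(f)$. In this paper we study the inverse problem of deciding which groups of quadratic characters are of the form $\Xi(f)$.

The first examples with trivial character were found by computation in the 1970s; see Doi and Yamauchi \cite{DY} and Koike \cite{Ko}. Ribet \cite{Ri} pointed out that it would be interesting to have an a priori construction of forms with inner twists. Families of $\Q$-curves give infinitely many examples with small twist groups (see Quer \cite{Qu}). In the opposite direction, inner twists can be excluded by local conditions, as in the work of Dieulefait and Wiese \cite{DW}. Forcing them is harder. One can arrange that $f$ and $f \otimes \eta$ have the same level and the same local types, but one must then show that they lie in a single Galois orbit. Dieulefait, Pacetti and Tsaknias \cite{DPT} observed that a suitable generalization of Maeda's conjecture would make the existence of inner twists a purely local matter. That conjecture is open even in level one.

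We solve the inverse problem unconditionally for all groups of characters of odd conductor, in every even weight. As far as we know, it had not been shown before that $\Xi(f)$ can be arbitrarily large. Our method also treats many groups of even conductor, but not all of them, and it gives no bound on the level.

\section{Main theorems and outline of paper}
Let $f = \sum a_n q^n$ be a non-CM newform with trivial character and coefficient field $K_f$.

\begin{definition}
A primitive Dirichlet character $\eta$ is an \underline{inner twist} of $f$ if there is an automorphism $\gamma$ of $K_f$ such that $\gamma(a_p) = \eta(p)a_p$ for almost all primes $p$. We write $\Xi(f)$ for the set of inner twists of $f$.
\end{definition}

Comparing Nebentypus characters gives $\eta^2 = 1$, and it follows that $\Xi(f)$ is a finite group under multiplication. We identify Dirichlet characters with characters of $G_\Q = \Gal(\overline{\Q}/\Q)$.

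\begin{theorem}\label{main}
Let $k \geq 2$ be even. Let $\Xi$ be a finite group of quadratic Dirichlet characters and let $M$ be the field it cuts out. Assume that the decomposition group at $2$ in $\Gal(M/\Q)$ has order at most $2$.
\begin{enumerate}
\item If $M$ contains neither $\sqrt{-1}$ nor $\sqrt{-2}$, then there are infinitely many non-CM newforms $f$ of weight $k$ and trivial character, no two of which are twists of each other, such that $\Xi(f) = \Xi$.
\item In all cases there is an odd prime $\ell$, unramified in $M$, such that the same conclusion holds with $\Xi(f) = \Xi \times \langle (\frac{\cdot}{\ell}) \rangle$.
\end{enumerate}
In particular, part 1 applies to every group $\Xi$ whose elements have odd conductor.
\end{theorem}

We do not treat fields $M$ of local degree $4$ or $8$ at $2$. This does not affect the following consequences.

\begin{corollary}\label{groups}
Fix an even weight $k \geq 2$. A finite group is isomorphic to $\Xi(f)$ for some non-CM newform $f$ of weight $k$ and trivial character if and only if it is an elementary abelian $2$-group. Every quadratic Dirichlet character is an inner twist of such a form.
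\end{corollary}

\begin{corollary}\label{abelian}
Let $M$ be a multiquadratic field of degree $2^s$ that is unramified at $2$. There are infinitely many non-CM $\Q$-simple factors $A$ of Jacobians $J_0(N)$ such that $M$ is the smallest field over which all endomorphisms of $A$ are defined. Over $\overline{\Q}$, each of them is isogenous to the $2^s$-th or $2^{s-1}$-th power of a simple abelian variety.
\end{corollary}

Our strategy is to make all the twists visible at a single place of $K_f$. We fix a multiquadratic extension $K/E$ of local fields in advance, and we build a Galois representation $\rho$ over $K$ on which $\Gal(K/E)$ acts through twisting. A local field of odd residue characteristic has only four square classes, so we are obliged to work at $2$. Once $\rho$ is geometric, it comes from a newform by the following result.

\begin{theorem}[Tung \cite{Tu}, Khare--Wintenberger \cite{KW}, Kisin \cite{Ki09}]\label{FM}
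Let $\rho : G_\Q \to \GL_2(\overline{\Q}_2)$ be continuous, odd and finitely ramified. Assume that $\rho$ is de Rham at $2$ with distinct Hodge--Tate weights and that its residual image is not solvable. Then $\rho$ is a twist of the representation attached to a newform.
\end{theorem}

As in Fakhruddin, Khare and Patrikis \cite{FKP}, who work with large $p$, we obtain $\rho$ in two stages. The first stage produces an infinitely ramified representation, following Ramakrishna \cite{Ra} and Khare, Larsen and Ramakrishna \cite{KLR}. The second stage approximates it by a geometric one.

The first stage is where the prime $2$ causes real trouble. The doubling method of \cite{KLR} and \cite{FKP} requires the residual adjoint module and its Tate dual to have no common constituent, and at $2$ they have the same constituents. We replace doubling by a reciprocity law that comes from a Clifford group. It is modeled on the quadratic forms on Galois cohomology used by Poonen and Rains \cite{PR} and by Klagsbrun, Mazur and Rubin \cite{KMR}. There is also one dual class, attached to the first order part of $\rho$, on which the auxiliary primes give us no freedom. This class already requires special care in the work of Khare and Ramakrishna \cite{KR} and Camporino \cite{Cam} on ramified coefficient rings. We deal with it by moving in a family of local lifts at the prime $\ell$.

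In section \ref{symmetric} we fix the coefficients, the residual representation and the local lifts. In section \ref{sufficiency} we state the outcome of the first stage and reduce the second stage to a bound on a dual Selmer group. That bound is achieved in section \ref{shrinking}, and Theorem \ref{main} is deduced in section \ref{mainproof}. The first stage is carried out in section \ref{first}.

We use the following notation. For a place $v$ of $\Q$, let $G_v \subset G_\Q$ be a decomposition group. For an odd prime $p$, let $\sigma_p \in G_p$ be an arithmetic Frobenius and let $\tau_p$ lift a generator of tame inertia, so $\sigma_p\tau_p\sigma_p^{-1} = \tau_p^p$ in the tame quotient. When a prime $q$ is supplied by the Chebotarev density theorem, we choose $G_q$ so that $\sigma_q$ has exactly the prescribed image. We write $\eps$ for the $2$-adic cyclotomic character and give it Hodge--Tate weight $1$. For Poitou--Tate duality and the Greenberg--Wiles formula we refer to Chapter VIII of \cite{NSW}.

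\section{Symmetric representations and their local lifts}\label{symmetric}
Fix $k$, $\Xi$ and $M$ as in Theorem \ref{main}, and let $\eta_1, \ldots, \eta_s$ be a basis of $\Xi$. Let $L/\Q_2$ be a quadratic extension containing the completion of $M$ at a place above $2$, and let $\eta_L$ be the associated character of $\Q_2^\times$. Extend $\eta_L$ to a character $\theta_0$ of $L^\times$ of $2$-power order. Choose $u \geq 3$ such that $\theta_0^{2^u} = 1$ and $e := 2^{u-1} > 2s$. Let $\zeta$ be a root of unity of order $2^u$, and put
\[
E = \Q_2(\sqrt{-3}, \zeta), \qquad \pi = \zeta - 1.
\]
The ring of integers $\OO$ of $E$ has uniformizer $\pi$, residue field $\F = \F_4$ and ramification index $e$. The field $E$ contains every quadratic extension of $\Q_2$.

Normalize local class field theory so that $\eps$ corresponds to $x \mapsto x|x|$ on $\Q_2^\times$. Using a fixed $\sqrt{2} \in E$, define
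\[
\theta(z) = \theta_0(z)\, z^{k/2}\, \bar{z}^{1 - k/2}\, |z\bar{z}|^{1/2} \qquad (z \in L^\times).
\]
This takes values in $\OO^\times$, so it is a character of $G_L$. The representation $\Ind_{G_L}^{G_2}\theta$ has determinant $\eps$. It is potentially crystalline with Hodge--Tate weights $k/2$ and $1 - k/2$.

Let $\bG = \SL_2(\F) \cong A_5$. Noether's problem for $A_5$ over $\Q$ has a positive answer by Maeda \cite{Ma}. By Saltman \cite[\S 5]{Sa} it follows that any finite collection of homomorphisms $G_v \to \bG$ comes, up to conjugacy, from a homomorphism $G_\Q \to \bG$. Hence we may fix $\brho : G_\Q \to \bG$ with the following properties:
\begin{enumerate}
\item $\brho|_{G_2}$ is the reduction of $\Ind\theta$, and complex conjugation has non-trivial image;
\item inertia has image of order $2$ at $3$, at $5$, and at every odd prime that ramifies in $M$;
\item $\brho$ is surjective (prescribe Frobenius elements of orders $3$ and $5$ at two other primes).
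\end{enumerate}
Note that $\brho$ is tame at all odd primes. Let $S_0$ consist of $2$, $\infty$ and the primes where $\brho$ ramifies. Choose a prime $\ell$ that splits completely in the field cut out by $\brho$ and is congruent to $1$ modulo $2^{u+1}$ and modulo every odd prime in $S_0$. Then $\ell$ splits in $M$, and the character $\eta_0$ of $\Q(\sqrt{\ell})$ is trivial on $G_v$ for $v \in S_0$. Put
\[
S = S_0 \cup \{\ell\}, \qquad \Xi' = \Xi \times \langle \eta_0 \rangle, \qquad M' = M(\sqrt{\ell}).
\]

Define units $u_0 = \zeta = 1 + \pi$ and $u_i = 1 + 2\pi^{2i-1}$ for $1 \leq i \leq s$. The valuations of the $u_i - 1$ are distinct, odd and less than $2e$, so the $u_i$ are independent modulo squares. Let $K = E(\sqrt{u_0}, \ldots, \sqrt{u_s})$.

From now on $\Delta$ denotes one of the two groups $\Xi'$ and $\Xi$. Put $E_{\Xi'} = E$ and $E_\Xi = E(\sqrt{\zeta})$. Let $\OO_\Delta$ be the ring of integers of $E_\Delta$, and let $\varpi$ be a uniformizer. The residue field is $\F$ in both cases. For $g \in G_\Q$ set
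\[
\nu_\Delta(g) = \prod_{\eta_i \in \Delta,\ \eta_i(g) = -1} \sqrt{u_i},
\]
and write $\nu = \nu_{\Xi'}$. There is an isomorphism $\eta \mapsto \gamma_\eta$ from $\Delta$ onto $\Gal(K/E_\Delta)$ such that $\gamma_\eta(\nu_\Delta) = \eta\nu_\Delta$.

\begin{definition}
Let $G$ be $G_\Q$ or some $G_v$, and let $R$ be $\OO_\Delta$ or $\OO_\Delta/\varpi^n$. A \underline{$\Delta$-representation} of $G$ over $R$ is a continuous map $r : G \to \GL_2(R)$ such that
\[
r(g)r(h) = \frac{\nu_\Delta(gh)}{\nu_\Delta(g)\nu_\Delta(h)}\, r(gh) \qquad \text{and} \qquad \det r = \eps\nu_\Delta^{-2}.
\]
\end{definition}

The map $r \mapsto \rho = \nu_\Delta r$ identifies $\Delta$-representations over $\OO_\Delta$ with continuous homomorphisms $\rho : G \to \GL_2(\OO_K)$ that satisfy
\begin{equation}\label{symmetry}
\det\rho = \eps \qquad \text{and} \qquad \gamma_\eta(\rho) = \eta\rho \quad \text{for all } \eta \in \Delta.
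\end{equation}
Modulo $\varpi$, a $\Delta$-representation is a homomorphism to $\bG$. Let $\g = \mathfrak{sl}_2(\F)$ with the adjoint action of $\brho$. Since the scalar factor in the definition is a fixed $2$-cocycle, the usual deformation theory applies. That is, a $\Delta$-representation modulo $\varpi^n$ that reduces to $\brho$ lifts modulo $\varpi^{n+1}$ if and only if a class in $H^2(G, \g)$ vanishes. If $r$ is one lift, then the others are $(1 + \varpi^n h)r$ with $h \in Z^1(G, \g)$.

The trace pairing identifies the dual of $\g$ with $\g^* = M_2(\F)/\F$. In characteristic $2$ the scalars lie in $\g$. Put $W = \g/\F$, which is the kernel of $\tr : \g^* \to \F$. It is the Frobenius twist of the standard module, so it is an irreducible $\F_2[\bG]$-module with endomorphism ring $\F$. We write $\nn = \mat{0}{1}{0}{0}$.

\begin{lemma}\label{modules}
\begin{enumerate}
\item We have $H^0(\bG, \g^*) = H^1(\bG, \g^*) = 0$.
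\item Every nonzero $\F_2[\bG]$-submodule of $\g^*$ contains $W$. Every proper $\F_2[\bG]$-submodule of $\g$ consists of scalars.
\item A class in $H^2(G_\Q, \g)$ that is trivial at every place is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Y \in M_2(\F)$ is invariant modulo scalars, then $g \mapsto gYg^{-1} - Y$ is a homomorphism from the perfect group $\bG$ to $\F$. Hence $Y$ is scalar, and $H^0(\bG, \g^*) = 0$. Part 2 follows by duality and the irreducibility of $W$.

The group $\bG$ is generated by an involution and one other element. A cocycle with values in $W$ sends the involution into its fixed line, so $\dim_\F H^1(\bG, W) \leq 3 - 2 = 1$. The connecting map $\F \to H^1(\bG, W)$ is injective and $H^1(\bG, \F) = 0$. Therefore $H^1(\bG, \g^*) = 0$. By the Chebotarev density theorem, $H^1(G_\Q, \g^*)$ then has no nonzero class that is locally trivial everywhere. Part 3 follows from Poitou--Tate duality.
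\end{proof}

\begin{proposition}\label{local}
For each $v \in S_0$ there is a $\Xi'$-representation $r_v$ of $G_v$ over $\OO$ that lifts $\brho|_{G_v}$, such that $\rho_v = \nu r_v$ has the following properties.
\begin{enumerate}
\item If $v = 2$, then $\rho_v \cong \Ind\theta$.
\item If $v = p$ is an odd prime, then $\rho_v$ is tame, $\rho_v(\tau_p)$ is non-scalar of finite order, and $\rho_v(\sigma_p)$ conjugates it to itself or to its inverse.
\end{enumerate}
\end{proposition}

\begin{proof}
It is enough to check \eqref{symmetry} on topological generators, and we are free to conjugate $\brho|_{G_v}$.

Let $v = 2$ and $w \in G_2 \setminus G_L$. Since $\nu$ is trivial on $G_L$, we may take
\[
\rho_v(g) = \diag(\theta(g), \theta(w^{-1}gw)) \quad (g \in G_L), \qquad \rho_v(w) = \nu(w)\begin{pmatrix} 0 & \theta(w^2)\nu(w)^{-2}\\ 1 & 0 \end{pmatrix}.
\]

For $v \in S_0$ the values of $\nu^2$ on $G_v$ lie in $1 + 2\pi\OO$. For $a \in 1 + 2\pi\OO$, put $T_a = \mat{1}{1}{a-1}{-1}$. This matrix has trace $0$, square $a$ and reduction $1 + \nn$. If $v = \infty$ and $c$ is complex conjugation, we take $r_v(c) = T_a$ with $a = \nu(c)^{-2}$.

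Let $v = p$ be odd, and suppose first that $\brho(\tau_p)$ has order $2$. We may assume $\brho(\tau_p) = 1 + \nn$, and then $\brho(\sigma_p) \in 1 + \F\nn$. Put $T = T_a$ with $a = \nu(\tau_p)^{-2}$. We claim that $\OO[T]$ contains an element with any given determinant $b \in 1 + 2\OO$ and any given reduction in $1 + \F\nn$. Indeed,
\[
\det(\alpha + \beta(1 + T)) = \alpha^2 + 2\alpha\beta + (1 - a)\beta^2.
\]
Take $\alpha = 1 + \sqrt{2}\,y$ with $y \in \OO$. By Hensel's lemma the determinant equals $b$ for some $\beta \equiv (b-1)/2 + y^2 \bmod \pi$. This residue takes every value as $y$ varies, which proves the claim.

The module $\OO^2$ is free of rank one over $\OO[T]$. Hence there is $J \in \GL_2(\OO)$ with $\det J = -1$ and $JTJ^{-1} = -T$, and its reduction lies in $1 + \F\nn$. Now put $\rho_v(\tau_p) = \sqrt{-1}\,\nu(\tau_p)T$, whose square is $-1$. Put $\rho_v(\sigma_p) = \nu(\sigma_p)X$ if $p \equiv 1 \bmod 4$ and $\rho_v(\sigma_p) = \nu(\sigma_p)JX$ if $p \equiv 3 \bmod 4$. Here $X \in \OO[T]$ is chosen by the claim so that $\rho_v(\sigma_p)$ has determinant $p$ and the correct reduction. The tame relation holds in both cases.

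Finally suppose that $\brho(\tau_p)$ has order $3$ or $5$, so $\nu(\tau_p) = 1$. Lift it to $T \in \SL_2(\OO)$ of the same order. We have $T^p = T^{\pm 1}$, because this holds in $\bG$. Lifts of a representation of a group of odd order are unique up to strict equivalence, so $\brho(\sigma_p)$ has a lift $X \in \GL_2(\OO)$ with $XTX^{-1} = T^p$. The algebra $\OO[T]$ is \'etale over $\OO$. After multiplying $X$ by an element of $1 + \pi\OO[T]$ we may therefore assume that $\det X = p\nu(\sigma_p)^{-2}$. We take $r_v(\tau_p) = T$ and $r_v(\sigma_p) = X$.
\end{proof}

At $\ell$ we use a family of lifts. Choose $\sigma_\ell$ with $\eta_0(\sigma_\ell) = 1$. For $\alpha \in 1 + \pi\OO$, let $r_{\ell,\alpha}$ be the $\Xi'$-representation that corresponds to the tame homomorphism
\[
\tau_\ell \mapsto \diag(\sqrt{\zeta}, 1/\sqrt{\zeta}), \qquad \sigma_\ell \mapsto \diag(\alpha, \ell/\alpha).
\]
It lifts the trivial representation $\brho|_{G_\ell}$ and has property 2 of Proposition \ref{local}. Let $\cC_v$ be the set of $\GL_2(\OO)$-conjugates of $r_v$ if $v \in S_0$, and of all the $r_{\ell,\alpha}$ if $v = \ell$. These sets are compact.

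\begin{definition}
Let $q \notin S$ be a prime such that every character in $\Delta$ is trivial on $G_q$. A $\Delta$-representation of $G_q$ over $\OO_\Delta$ is \underline{Steinberg} if it is tame and, in some basis of $\OO_\Delta^2$, it is given by
\[
\sigma_q \mapsto \begin{pmatrix} q & 1\\ 0 & 1\end{pmatrix}, \qquad \tau_q \mapsto \begin{pmatrix} 1 & t\\ 0 & 1\end{pmatrix}
\]
with $t \in \OO_\Delta$. We allow $t = 0$.
\end{definition}

\section{Sufficiency of a small dual Selmer group}\label{sufficiency}
The following theorem is the outcome of the first stage. We take it for granted until section \ref{first}, where it is proved.

\begin{theorem}\label{infinite}
There are a $\Xi'$-representation $r_\infty$ of $G_\Q$ over $\OO$ that lifts $\brho$ and an infinite set $Q_\infty$ of primes outside $S$, all split in $M'$, such that:
\begin{enumerate}
\item $r_\infty|_{G_v} \in \cC_v$ for all $v \in S$;
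\item $r_\infty$ is Steinberg at the primes of $Q_\infty$ and unramified outside $S \cup Q_\infty$;
\item $r_\infty$ maps the closed commutator subgroup of $G_\Q$ onto $\SL_2(\OO)$.
\end{enumerate}
\end{theorem}

Put $\rho_\infty = \nu r_\infty$. Then $r_\Delta = \nu_\Delta^{-1}\rho_\infty$ is a $\Delta$-representation over $\OO_\Delta$. Let $A = \mathfrak{sl}_2(\OO_\Delta)$ with the adjoint action of $r_\Delta$, and let $A^* = \Hom(A, \OO_\Delta(1))$. Write $A_j$ and $A_j^*$ for their reductions modulo $\varpi^j$, so $A_1 = \g$ and $A_1^* = \g^*$. By Lemma \ref{modules} we have $H^0(G_\Q, A_j^*) = 0$ for all $j$. Consequently
\begin{equation}\label{injective}
H^1(G_\Q, A_j^*) \to H^1(G_\Q, A_m^*) \text{ is injective for } j \leq m.
\end{equation}

Let $n \geq m \geq 1$ be integers, to be specified later. We say that a prime $q \notin S$ is \emph{admissible} if $r_\Delta|_{G_q} \bmod \varpi^n$ has a Steinberg lift. A finite set $Q$ of admissible primes is \emph{admissible} if $r_\Delta \bmod \varpi^n$ is unramified outside $S \cup Q$. Every sufficiently large finite subset of $Q_\infty$ is admissible.

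Call $g \in G_\Q$ a \emph{Steinberg element} if $\eta(g) = 1$ for all $\eta \in \Delta$, the matrix $r_\Delta(g)$ is not scalar modulo $\varpi$, and its characteristic polynomial is $(X-1)(X - \eps(g))$. Two matrices that are not scalar modulo $\varpi$ are conjugate as soon as they have the same characteristic polynomial. So if $r_\Delta \bmod \varpi^n$ is unramified at $q \notin S$ and $\sigma_q$ is close enough to a Steinberg element, then $q$ is admissible, and there is a Steinberg lift with $t = 0$.

Fix an admissible set $Q$. For each place $v$ we define a compact set $\cD_v$ of $\Delta$-representations of $G_v$ over $\OO_\Delta$ that lift $\brho|_{G_v}$. For $v \in Q$ it consists of the Steinberg lifts, and for $v \notin S \cup Q$ of the unramified lifts. For $v \in S \setminus \{2\}$ it consists of all lifts. For $v = 2$ it consists of the lifts $r$ such that $\nu_\Delta r$ is potentially crystalline with the same Hodge--Tate weights and inertial type as $\rho_\infty|_{G_2}$. Choose a base point $r_v^0 \in \cD_v$ that is congruent to $r_\Delta|_{G_v}$ modulo $\varpi^n$, taking $r_v^0 = r_\Delta|_{G_v}$ if $v \in S$. Put $d_2 = 4$, $d_\infty = 2$, and $d_v = 3$ for all other $v$. The next lemma is the analogue for $\Delta$-representations of the local results in \cite{FKP}.

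\begin{lemma}\label{tangent}
For each $v$ there is a saturated submodule $Z_v \subset Z^1(G_v, \Ad^0 r_v^0)$ of rank $d_v$ that contains the coboundaries and has the following property. There is an integer $n_0 \geq m$, depending only on $m$ and $r_\Delta$, such that if $r \in \cD_v$ is congruent to $r_v^0$ modulo $\varpi^{n_0}$, then
\[
(1 + \varpi^a z)r \bmod \varpi^{a+m}
\]
lifts to an element of $\cD_v$ for all $a \geq n_0$ and $z \in Z_v$.
\end{lemma}

\begin{proof}
For $v \notin S \cup Q$ take the unramified cocycles.

Let $v = q \in Q$, and use a basis in which $r_q^0$ has the standard form. Let $Z_q$ be spanned by the coboundaries of elements of $M_2(\OO_\Delta)$ and by the cocycle $z_0$ with $z_0(\sigma_q) = 0$ and $z_0(\tau_q) = \nn$. The values of these coboundaries at $\sigma_q$ form a direct summand of rank $2$, and those that vanish at $\sigma_q$ are multiples of $z_0$. So $Z_q$ is saturated of rank $3$. Its elements act by conjugating and by changing $t$. The kernel of $\nn$ is the image of $r_q^0(\sigma_q) - 1$, so $Z_q/\varpi^m$ depends only on $r_q^0 \bmod \varpi^m$. Thus any $n_0 \geq m$ works.

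Let $v \in S$. Consider the lifts of $\brho|_{G_v}$ to $\OO_K$ with determinant $\eps$, imposing the potentially crystalline condition if $v = 2$. We claim that near $\rho_\infty|_{G_v}$ they form a $K$-analytic manifold of dimension $d_v$. If $v = p$ is odd, the inertia invariants in $\Ad^0\rho_\infty \otimes K$ form a line on which $\sigma_p$ acts by $\pm 1$. By local duality $H^2(G_p, \Ad^0\rho_\infty \otimes K) = 0$, and the space of cocycles has dimension $3$. At $\infty$ the group $H^2$ again vanishes, and the space of cocycles has dimension $2$. At $2$, the generic fibre of the framed potentially crystalline lifting ring is formally smooth of dimension $5$ by \cite[Theorem 3.3.8]{Ki08}. Fixing the determinant removes the one dimension that comes from unramified twists.

Embed this manifold in an affine space by recording the values of $\nu_\Delta^{-1}\rho$ on finitely many topological generators of $G_v$. The maps $\rho \mapsto \eta\gamma_\eta(\rho)$ preserve the manifold and fix the base point. In our coordinates they give the usual action of $\Gal(K/E_\Delta)$. Writing the manifold as a graph over its tangent space, we see that it is defined over $E_\Delta$. Hence $\cD_v$ is, near $r_v^0$, the graph of an analytic function $\Phi$ on an $E_\Delta$-space of cocycles of dimension $d_v$, with $\Phi(0) = 0$ and $d\Phi(0) = 0$. Let $Z_v$ be the lattice of integral cocycles in this space. If $n_0$ is large, then $\Phi(y + \varpi^a z) \equiv \Phi(y) \bmod \varpi^{a+m}$ for all $y \in \varpi^{n_0}Z_v$, $z \in Z_v$ and $a \geq n_0$. Since $S$ is finite, this proves the lemma.
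\end{proof}

From now on we take $n = n_0 + m$. For $j \leq m$ the module $Z_v/\varpi^j$ embeds in $Z^1(G_v, A_j)$ and contains the coboundaries. Let $L_{v,j}$ be its image in $H^1(G_v, A_j)$. Let $\Sel_j(Q) \subset H^1(G_\Q, A_j)$ be the Selmer group defined by the $L_{v,j}$, and let $\Sel_j^*(Q) \subset H^1(G_\Q, A_j^*)$ be the one defined by their annihilators. The following is the relative lifting argument of \cite{FKP}.

\begin{proposition}\label{lifting}
Suppose that $\varpi^{m-1}\Sel_m^*(Q) = 0$. Then there is a $\Delta$-representation $r$ of $G_\Q$ over $\OO_\Delta$ that lifts $\brho$ and satisfies $r|_{G_v} \in \cD_v$ for every $v$.
\end{proposition}

\begin{proof}
By \eqref{injective}, the hypothesis says that $\Sel_m^*(Q)$ has trivial image in $H^1(G_\Q, A_1^*)$.

For $b \geq n$ we construct $\Delta$-representations $r^{(b)}$ modulo $\varpi^b$ whose restriction to each $G_v$ lifts to $\cD_v$, such that $r^{(b+1)} \equiv r^{(b)} \bmod \varpi^{b+1-m}$. We start with $r^{(n)} = r_\Delta \bmod \varpi^n$. Given $r^{(b)}$, choose local lifts $r_v' \in \cD_v$. They are congruent to $r_v^0$ modulo $\varpi^{n_0}$. By part 3 of Lemma \ref{modules}, $r^{(b)}$ has a global lift $\tilde{r}$ modulo $\varpi^{b+1}$. Write $\tilde{r}|_{G_v} = (1 + \varpi^b z_v)r_v'$ with $z_v \in Z^1(G_v, A_1)$. Almost all the $z_v$ are unramified.

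The family $(\varpi^{m-1}z_v)_v$ pairs with $\Sel_m^*(Q)$ through the image of that group in $H^1(G_\Q, A_1^*)$, so the pairing is zero. By Poitou--Tate duality there is $h \in Z^1(G_\Q, A_m)$ such that $\varpi^{m-1}z_v - h|_{G_v} \in Z_v/\varpi^m$ for all $v$. Put
\[
r^{(b+1)} = (1 - \varpi^{b+1-m}h)\tilde{r}.
\]
Since $b + 1 - m \geq n_0 \geq m$, this is a $\Delta$-representation modulo $\varpi^{b+1}$, and its restrictions lift to the $\cD_v$ by Lemma \ref{tangent}. The sequence $r^{(b)}$ converges. Its limit has the required property because each $\cD_v$ is compact.
\end{proof}

\section{Shrinking the dual Selmer group}\label{shrinking}
We now show that the hypothesis of Proposition \ref{lifting} can always be met.

\begin{proposition}\label{kill}
There is an integer $m$, depending only on $r_\Delta$, such that every admissible set is contained in an admissible set $Q$ with $\varpi^{m-1}\Sel_m^*(Q) = 0$.
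\end{proposition}

Since $\g$ is not semisimple, an auxiliary prime detects a Selmer class only up to a bounded power of $\varpi$. We keep these losses from accumulating by using the length of $\Sel_m(Q)$ as the measure of progress.

Let $\cG_\infty$ be the image of $\rho_\infty$. There is an integer $C$ with the following properties, for all $j$:
\begin{enumerate}
\item the $\OO_\Delta$-span of the image of $G_\Q$ in $\End(A)$ contains $\varpi^C\End(A)$, and similarly for $A^*$;
\item $\len H^0(G_\Q, A_j) \leq C$;
\item $\varpi^C$ annihilates $H^1(\cG_\infty, A_j)$ and $H^1(\cG_\infty, A_j^*)$.
\end{enumerate}
Indeed, $\SL_2(\OO)$ is a normal subgroup of $\cG_\infty$ and acts absolutely irreducibly on $A[1/2]$ and $A^*[1/2]$. This gives 1, and it bounds the invariants of $\SL_2(\OO)$ in $A_j$ and $A_j^*$, which gives 2. By Lazard \cite[Chapter V]{La} and Whitehead's lemma, the groups $H^1$ of $\SL_2(\OO)$ with coefficients in $A$ and $A^*$ are finite, and the groups $H^2$ are finitely generated. So $H^1(\SL_2(\OO), A_j)$ and $H^1(\SL_2(\OO), A_j^*)$ have bounded order, and 3 follows by inflation-restriction.

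Let $e_\Delta$ be the $\varpi$-adic valuation of $2$. We put
\[
c = 4C + e_\Delta + 1, \qquad m = 2c.
\]

\begin{lemma}\label{compare}
If $\varpi^{m-1}\Sel_m^*(Q) \neq 0$, then $\varpi^{m-2C-1}\Sel_m(Q) \neq 0$.
\end{lemma}

\begin{proof}
We omit $Q$ from the notation. For $j \leq m$ we have $\len L_{v,j} - \len H^0(G_v, A_j) = j(d_v - 3)$, and $\sum_v (d_v - 3) = 0$. So the Greenberg--Wiles formula gives
\begin{equation}\label{GW}
0 \leq \len\Sel_j - \len\Sel_j^* = \len H^0(G_\Q, A_j) \leq C.
\end{equation}
Take $j = m - 2C - 1$. By \eqref{injective}, $\Sel_j^*$ embeds in the $\varpi^j$-torsion of $\Sel_m^*$. The hypothesis therefore gives $\len\Sel_m^* \geq \len\Sel_j^* + 2C + 1$. By \eqref{GW} we obtain $\len\Sel_m \geq \len\Sel_j + C + 1$.

Because each $Z_v$ is saturated and contains the coboundaries, the kernel of $\Sel_m \to H^1(G_\Q, A_{m-j})$ is the image of $\Sel_j$. Thus the image of $\Sel_m$ in $H^1(G_\Q, A_{m-j})$ has length greater than $C$. On the other hand, the kernel of $H^1(G_\Q, A_{m-j}) \to H^1(G_\Q, A_m)$ has length at most $C$. The composite of the two maps is multiplication by $\varpi^j$, so $\varpi^j\Sel_m \neq 0$.
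\end{proof}

\begin{proof}[Proof of Proposition \ref{kill}]
Let $Q$ be admissible and suppose that $\varpi^{m-1}\Sel_m^*(Q) \neq 0$. It suffices to find an admissible prime $q$ such that $\Sel_m(Q \cup \{q\})$ has smaller length than $\Sel_m(Q)$. By Lemma \ref{compare} there are cocycles $\varphi$ and $\psi$ whose classes lie in $\Sel_m(Q)$ and $\Sel_m^*(Q)$ respectively and are not killed by $\varpi^{m-2C-1}$.

Let $g_0$ be the Frobenius at some prime of $Q_\infty$. It is a Steinberg element, and we use a basis in which $B = r_\Delta(g_0)$ has the standard form. Define surjective linear forms
\[
\lambda : A_m \to \OO_\Delta/\varpi^m,\ \ X \mapsto \tr(XB), \qquad\qquad \mu : A_m^* \to \OO_\Delta/\varpi^m,\ \ Y \mapsto Y(\nn).
\]
Let $H = \ker\rho_\infty$. By \eqref{symmetry}, $\eps$ and the characters in $\Xi'$ are trivial on $H$. Property 3 of $C$ shows that $\varphi(H)$ is not killed by $\varpi^{m-3C-1}$. The $\OO_\Delta$-span of $\varphi(H)$ is stable under $G_\Q$, so it contains $\varpi^{4C}A_m$ by property 1. Hence the image of the homomorphism $h \mapsto \lambda(\varphi(h)) \bmod \varpi^c$ contains an element of order at least $4$. Each of its fibres therefore has Haar measure at most $1/4$ in $H$. The same holds for $\mu \circ \psi$. Since $\varphi(hg_0) = \varphi(h) + \varphi(g_0)$, and similarly for $\psi$, there is $h \in H$ such that
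\[
\lambda(\varphi(hg_0)) \not\equiv 0 \quad \text{and} \quad \mu(\psi(hg_0)) \not\equiv 0 \pmod{\varpi^c}.
\]
Choose $q \notin S \cup Q$ such that $\sigma_q$ agrees with $hg_0$ on $M'$ and on the fields cut out by $r_\Delta \bmod \varpi^n$, $\varphi$ and $\psi$. Then $q$ is admissible.

The module $A_m$ is unramified at $q$. By the description of $Z_q$, every cocycle $z$ representing a class in $\Sel_m(Q \cup \{q\})$ satisfies $\lambda(z(\sigma_q)) = 0$ and $z(\tau_q) = t(z)\nn$ for some $t(z) \in \OO_\Delta/\varpi^m$. The kernel of $t$ is contained in the kernel of $z \mapsto \lambda(z(\sigma_q))$ on $\Sel_m(Q)$. By the choice of $q$, it has length at most $\len\Sel_m(Q) - (m - c + 1)$.

The local pairings of $z$ with $\psi$ vanish at all places other than $q$, so by reciprocity the pairing at $q$ vanishes too. Up to a unit this pairing is $t(z)\mu(\psi(\sigma_q))$. Thus the image of $t$ has length at most $c - 1$. Since $m = 2c$, we conclude that
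\[
\len\Sel_m(Q \cup \{q\}) \leq \len\Sel_m(Q) - 2. \qedhere
\]
\end{proof}

\section{Proof of Main Theorem}\label{mainproof}
We take $\Delta = \Xi$ for part 1 of Theorem \ref{main} and $\Delta = \Xi'$ for part 2. Let $M_\Delta$ be the field cut out by $\Delta$, and let $M_S$ be the largest multiquadratic field unramified outside $S$. The next lemma provides the primes that rule out unwanted twists.

\begin{lemma}\label{generate}
The images of the Steinberg elements generate $\Gal(M_S/M_\Delta)$.
\end{lemma}

\begin{proof}
Let $g \in G_\Q$. By part 3 of Theorem \ref{infinite}, we can multiply $g$ by an element of the closed commutator subgroup so that $r_\infty(g)$ becomes any given matrix in $\GL_2(\OO)$ of determinant $\eps(g)\nu(g)^{-2}$. This does not change the image of $g$ in $\Gal(M_S/\Q)$. If $g$ is trivial on $M'$, we choose the matrix $\mat{\eps(g)}{1}{0}{1}$ and obtain a Steinberg element. This settles the case $\Delta = \Xi'$.

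Suppose $\Delta = \Xi$. The hypothesis of part 1 says that $M \cap \Q(\mu_{2^\infty})$ is real. So there is $g$ that is trivial on $M$ and satisfies $\eps(g) = \eta_0(g) = -1$. We arrange that $r_\infty(g) = \mat{1}{1}{\zeta^{-1}-1}{-1}$. Then $r_\Delta(g) = \sqrt{\zeta}\,r_\infty(g)$ has trace $0$ and determinant $-1$, and it is not scalar modulo $\varpi$. Hence $g$ is a Steinberg element. Together with $\Gal(M_S/M')$ it generates $\Gal(M_S/M)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $m$ be as in Proposition \ref{kill}. By Lemma \ref{generate} there is an admissible set $Q$ whose Frobenius elements generate $\Gal(M_S/M_\Delta)$. After enlarging $Q$, Propositions \ref{kill} and \ref{lifting} give a $\Delta$-representation $r$ over $\OO_\Delta$ with $r|_{G_v} \in \cD_v$ for all $v$.

The homomorphism $\rho = \nu_\Delta r$ is odd, unramified outside $S \cup Q$, and potentially crystalline at $2$ with weights $k/2$ and $1 - k/2$. Its residual image is $A_5$. The twist $\rho \otimes \eps^{k/2-1}$ has weights $k-1$ and $0$ and determinant $\eps^{k-1}$. By Theorem \ref{FM} it is attached to a newform $f$ of weight $k$ and trivial character, by means of an embedding $K_f \subset K$. Since $A_5$ is not solvable, $f$ does not have CM.

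Let $\eta \in \Delta$. Taking traces in \eqref{symmetry} gives $\gamma_\eta(a_p) = \eta(p)a_p$ for almost all $p$. So $\gamma_\eta$ preserves $K_f$, and $\Delta \subset \Xi(f)$.

For the converse, let $q \in Q$. If $\rho$ were unramified at $q$, we would have $a_q = q^{k/2-1}(1 + q)$, contrary to Deligne's bound. By local-global compatibility \cite{Car} it follows that $q$ divides the level of $f$ exactly once, so $a_q = \pm q^{k/2-1}$. Now let $\eta \in \Xi(f)$. The newform attached to $f \otimes \eta$ is conjugate to $f$, so it has the same level. Hence $\eta$ is unramified at every prime whose square does not divide the level, and in particular $\eta$ factors through $\Gal(M_S/\Q)$. Since $a_q$ is a nonzero rational number, we have $\eta(q) = 1$ for all $q \in Q$. Thus $\eta \in \Delta$, and $\Xi(f) = \Delta$.

Finally, the finite set of primes at which a newform is a twist of the Steinberg representation does not change under twisting. For our form this set contains $Q$, which may be taken to contain any finite subset of $Q_\infty$. We therefore obtain infinitely many twist classes.
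\end{proof}

Corollary \ref{groups} follows at once. For Corollary \ref{abelian}, take $k = 2$ and let $A_f$ be the abelian variety attached to $f$. The smallest field of definition of its endomorphisms is the field cut out by $\Xi(f)$ \cite[Proposition 2.1]{GL}. By \cite[\S 5]{Ri}, its geometric endomorphism algebra is a central simple algebra of degree $|\Xi(f)|$ whose Brauer class has order at most $2$. This gives the stated decomposition.

\section{Obtaining an infinitely ramified lift}\label{first}
It remains to prove Theorem \ref{infinite}. We lift one power of $\pi$ at a time and add one Steinberg prime at each step. We begin by showing that the twist by $\eta_0$ forces every lift to have large image.

Let $r$ be a $\Xi'$-representation of $G_\Q$ modulo $\pi^{n+1}$ that lifts $\brho$, where $n \geq 1$. Since $\OO/\pi^2 = \F[\pi]/\pi^2$, we can write $r \equiv (1 + \pi x)\brho \bmod \pi^2$. Modulo scalars, $x$ is a cocycle with values in $\g^*$. From $\det r(\tau_\ell) = \zeta^{-1}$ we get
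\begin{equation}\label{tracex}
\tr x(\tau_\ell) = 1.
\end{equation}
Let $H$ be the open normal subgroup of $G_\Q$ that consists of the elements $g$ that fix $M'(\sqrt{-1})$ and satisfy $r(g) = 1$. Put $\cG = G_\Q/H$.

\begin{lemma}\label{image}
The map $r$ identifies $[\cG, \cG]$ with $\SL_2(\OO/\pi^{n+1})$. The space $H^1(\cG, \g^*)$ is one-dimensional over $\F$ and is spanned by $x$.
\end{lemma}

\begin{proof}
The map $r$ preserves commutators, and it is an injective homomorphism from $[\cG, \cG]$ to $\SL_2(\OO/\pi^{n+1})$. The image surjects onto $\bG$. For $1 \leq j \leq n$, let $V_j \subset \g$ be the set of leading terms $Z$ of the elements $1 + \pi^j Z$ in the image. It is an $\F_2[\bG]$-submodule.

Write $r(\tau_\ell) = 1 + \pi Y$. Taking commutators with $\tau_\ell$ shows that $V_1$ contains $gYg^{-1} - Y$ for all $g \in \bG$, and that $V_{j+1} \supset [Y, V_j]$. By \eqref{tracex}, $Y$ is not scalar modulo $\pi$, so Lemma \ref{modules} gives $V_1 = \g$. Moreover $[\g, \g]$ consists of scalars, so \eqref{tracex} implies that $[Y, Z] \equiv Z$ modulo scalars for all $Z \in \g$. By induction $V_j = \g$ for all $j$, which proves the first statement.

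Let $P = \ker(\cG \to \bG)$ and $P' = P \cap [\cG, \cG]$. Since $\tau_\ell \in P$, the same argument shows that $[P, P]$ contains the congruence subgroup of level $\pi^2$ in $[\cG, \cG]$. By Lemma \ref{modules}, $H^1(\cG, \g^*)$ embeds in $\Hom_{\bG}(P, \g^*)$. The action of $\bG$ on $P/P'$ is trivial and $\g^*$ has no invariants, so an equivariant homomorphism $P \to \g^*$ is determined by its restriction to $P'$. That restriction factors through $V_1 = \g$, kills the scalars, and has image in $W$. Hence $H^1(\cG, \g^*)$ embeds in $\End_{\F_2[\bG]}(W) = \F$. The class of $x$ is nonzero by \eqref{tracex}.
\end{proof}

When a cocycle is allowed to ramify at a new prime $q$, the Chebotarev density theorem does not control its value at $\sigma_q$. We need this value in order to keep the lift Steinberg at $q$. The next two lemmas show that it is determined by the behavior of the cocycle at the other places. Write $\Tr$ for the trace from $\F$ to $\F_2$.

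\begin{lemma}\label{clifford}
There are $\kappa \in \F^\times$ and a central extension $1 \to \{\pm 1\} \to \Theta \to \g \to 1$ with a compatible action of $\bG$, such that the commutator of lifts of $X, Y \in \g$ is $(-1)^{\Tr(\kappa\tr(XY))}$.
\end{lemma}

\begin{proof}
Let $U \subset \bG$ be a subgroup of order $5$ and let $D$ be its normalizer, which has index $6$. The sum over $U$ defines a $D$-invariant projection $\mathrm{pr}$ from $\g$ onto the scalars. Define an equivariant map
\[
\iota : \g \to \F_2^{\bG/D} = \F_2^6, \qquad \iota(X)(gD) = \Tr\,\mathrm{pr}(g^{-1}Xg).
\]
By Lemma \ref{modules}, $\g$ has no trivial quotient, so the image of $\iota$ consists of vectors of even weight. By the same lemma the kernel consists of scalars, so it has order $2$. Thus $\iota$ maps $\g$ onto the space of vectors of even weight, and it maps the scalars onto the line spanned by $(1, \ldots, 1)$. The dot product therefore pulls back to a nondegenerate invariant form on $W$. Since $\End_{\F_2[\bG]}(W) = \F$, this form is $\Tr(\kappa\tr(XY))$ for some $\kappa \neq 0$.

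Consider the group generated by six anticommuting involutions in a Clifford algebra. It is a central extension of $\F_2^6$ by $\{\pm 1\}$, and $S_6$ acts on it by permuting the generators. The commutator of lifts of two vectors $a, b$ of even weight is $(-1)^{a \cdot b}$. Let $\Theta$ be the pullback of this extension along $\iota$.
\end{proof}

\begin{lemma}\label{reciprocity}
Let $T \supset S$ be a finite set of places. For $i = 1, 2$, let $q_i \notin T$ be a prime with $q_i \equiv 1 \bmod 4$ and $\brho(\sigma_{q_i}) = 1 + \nn$. Let $h_i \in Z^1(G_\Q, \g)$ be unramified outside $T \cup \{q_i\}$, with $h_i(\tau_{q_i}) = \nn$. Suppose that $h_1 - h_2$ is a coboundary at each place of $T \setminus \{\ell\}$, and that it is unramified with scalar values at $\ell$. Then
\[
\tr(\nn\, h_1(\sigma_{q_1})) = \tr(\nn\, h_2(\sigma_{q_2})).
\]
\end{lemma}

\begin{proof}
A cocycle $h$ defines a homomorphism $(h, \brho) : G_\Q \to \g \rtimes \bG$. The obstruction to lifting it to $\Theta \rtimes \bG$ is a class in $H^2(G_\Q, \{\pm 1\})$. Let $o_v(h) \in \{\pm 1\}$ be its local invariants. Each of them depends only on the class of $h|_{G_v}$, and it is $1$ if $h$ and $\brho$ are unramified at $v$. By reciprocity for the Brauer group, $\prod_v o_v(h) = 1$.

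Let $y \in \F$ and $h = yh_i$, and let $p$ be $\ell$ or $q_i$. The image of $G_p$ under $(h, \brho)$ is a $2$-group, so $o_p(h)$ is the value of the tame relator $\sigma_p\tau_p\sigma_p^{-1}\tau_p^{-p}$ on arbitrary lifts. Let $\vartheta \in \Theta$ lift $h(\tau_p)$. Since $\vartheta^4 = 1$ and $p \equiv 1 \bmod 4$, we find that
\[
o_p(h) = \bigl(\brho(\sigma_p)(\vartheta)\,\vartheta^{-1}\bigr) \cdot (-1)^{\Tr(\kappa\tr(h(\tau_p)h(\sigma_p)))}.
\]
For $p = \ell$ this is unchanged when a scalar is added to $h(\sigma_\ell)$. Hence $o_v(yh_1) = o_v(yh_2)$ for all $v \in T$, and so $o_{q_1}(yh_1) = o_{q_2}(yh_2)$. The first factor in the formula is the same for $q_1$ and $q_2$. Therefore $\Tr(\kappa y^2\tr(\nn\, h_i(\sigma_{q_i})))$ is independent of $i$ for every $y \in \F$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{infinite}]
We construct compatible $\Xi'$-representations $r_n$ of $G_\Q$ modulo $\pi^n$ and a strictly increasing sequence of finite sets $Q_n$ of primes split in $M'$. We require that $r_n$ be unramified outside $S \cup Q_n$, that it lift to $\cC_v$ at each $v \in S$, and that it have a Steinberg lift at each prime of $Q_n$. The limit then satisfies parts 1 and 2 of the theorem by compactness, and part 3 by Lemma \ref{image}. We start with $r_1 = \brho$ and $Q_1 = \emptyset$.

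Suppose $r_n$ is given. It lifts locally everywhere, so by Lemma \ref{modules} it has a global lift $r$ modulo $\pi^{n+1}$. Let $x$, $H$ and $\cG$ be attached to $r$ as above. Let $T \supset S \cup Q_n$ be a finite set outside which $r$ is unramified. For $v \in T$ choose a lift of $r_n|_{G_v}$ to $\OO$ that lies in $\cC_v$ if $v \in S$, is Steinberg if $v \in Q_n$, and is unramified otherwise. Write its reduction modulo $\pi^{n+1}$ as $(1 + \pi^n z_v)r$. Let $\cK \subset H^1(G_\Q, \g^*)$ be the finite group of classes that are unramified outside $T$; it contains $x$. For $\xi \in \cK$ let $\langle z, \xi \rangle \in \F$ be the sum over $v \in T$ of the local pairings of $z_v$ with $\xi$.

We keep one degree of freedom at $\ell$. If we replace the parameter $\alpha$ of the chosen lift by $\alpha(1 + \pi^n y)$, then $z_\ell$ changes by the unramified cocycle that sends $\sigma_\ell$ to $\diag(y, -y)$, which is the scalar $y$. By \eqref{tracex} this changes $\langle z, x \rangle$ by $y\tr x(\tau_\ell) = y$. So we can give $\langle z, x \rangle$ any value we like.

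Let $\phi \in \F$. We attach to $\phi$ a prime $q$ and a cocycle $h$ as follows. By Lemma \ref{image} there is $g$ in the commutator subgroup of $G_\Q$ such that
\[
r(g) = \begin{pmatrix} 1 & 1\\ \pi^n\phi & 1 + \pi^n\phi \end{pmatrix}.
\]
Since $\brho(g) = 1 + \nn$ fixes $\nn$, the quantity $\tr(\nn\,\xi(g))$ depends only on the class $\xi \in \cK$. Use the freedom at $\ell$ to arrange that $\langle z, x \rangle = \tr(\nn\, x(g))$.

The cocycle $x$ vanishes on $H$, so there is a homomorphism
\[
H \to \Hom_\F(\cK/\F x, \F), \qquad g' \mapsto \bigl(\xi \mapsto \tr(\nn\,\xi(g'))\bigr).
\]
It is surjective. Otherwise there would be $\xi \in \cK \setminus \F x$ such that $\Tr\tr(\nn\,\xi(g')) = 0$ for all $g' \in H$. But $\xi(H) \neq 0$ by Lemma \ref{image}, so $\xi(H) \supset W$ by Lemma \ref{modules}, and this is a contradiction. After multiplying $g$ on the left by an element of $H$, we may therefore assume that
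\begin{equation}\label{match}
\langle z, \xi \rangle = \tr(\nn\,\xi(g)) \qquad \text{for all } \xi \in \cK.
\end{equation}

Choose $q \notin T$ such that $\sigma_q$ agrees with $g$ in $\cG$ and on the fields cut out by the classes in $\cK$. Then $q$ splits in $M'(\sqrt{-1})$. There is a cocycle $G_q \to \g$ that sends $\tau_q$ to $\nn$, and its local pairing with $\xi \in \cK$ is $\tr(\nn\,\xi(\sigma_q))$. By \eqref{match} and Poitou--Tate duality, there is a cocycle $h : G_\Q \to \g$ that is unramified outside $T \cup \{q\}$, is cohomologous to $z_v$ at each $v \in T$, and satisfies $h(\tau_q) = \nn$. Put $\lambda = \tr(\nn\, h(\sigma_q))$.

If we carry out this construction for two values of $\phi$, the two families $(z_v)$ differ only at $\ell$, and there they differ by an unramified scalar cocycle. By Lemma \ref{reciprocity}, the resulting value of $\lambda$ is the same. We may thus carry it out once with $\phi = 0$ to find $\lambda$, and then a second time with $\phi = \lambda$. Using the second prime $q$ and the second cocycle $h$, we put
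\[
r_{n+1} = (1 + \pi^n h)r, \qquad Q_{n+1} = Q_n \cup \{q\}.
\]

At each $v \in T$, the representation $r_{n+1}$ is conjugate to the reduction of the chosen local lift. It remains to check the condition at $q$. The matrix $B = r_{n+1}(\sigma_q)$ has determinant $1$, so $q \equiv 1 \bmod \pi^{n+1}$. Its trace is
\[
2 + \pi^n\phi + \pi^n\tr\bigl(h(\sigma_q)(1 + \nn)\bigr) = 2 + \pi^n(\phi + \lambda) = 2.
\]
Hence $(B - 1)^2 = 0$. Let $e_1, e_2$ be the standard basis. The basis $(B-1)e_2, e_2$ is congruent to it modulo $\pi^n$, and in this new basis
\[
r_{n+1}(\sigma_q) = \begin{pmatrix} q & 1\\ 0 & 1\end{pmatrix}, \qquad r_{n+1}(\tau_q) = \begin{pmatrix} 1 & \pi^n\\ 0 & 1\end{pmatrix}.
\]
So $r_{n+1}|_{G_q}$ has a Steinberg lift, and the induction is complete.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Cam} M. Camporino, \emph{Lifting Galois representations to ramified coefficient fields}, arXiv:1409.2211.

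\bibitem{Car} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem{DPT} L. Dieulefait, A. Pacetti and P. Tsaknias, \emph{On the number of Galois orbits of newforms}, J. Eur. Math. Soc. 23 (2021).

\bibitem{DW} L. Dieulefait and G. Wiese, \emph{On modular forms and the inverse Galois problem}, Trans. Amer. Math. Soc. 363 (2011).

\bibitem{DY} K. Doi and M. Yamauchi, \emph{On the Hecke operators for $\Gamma_0(N)$ and class fields over quadratic number fields}, J. Math. Soc. Japan 25 (1973).

\bibitem{FKP} N. Fakhruddin, C. Khare and S. Patrikis, \emph{Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. 170 (2021).

\bibitem{GL} J. Gonz\'alez and J.-C. Lario, \emph{$\Q$-curves and their Manin ideals}, Amer. J. Math. 123 (2001).

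\bibitem{KLR} C. Khare, M. Larsen and R. Ramakrishna, \emph{Constructing semisimple $p$-adic Galois representations with prescribed properties}, Amer. J. Math. 127 (2005).

\bibitem{KR} C. Khare and R. Ramakrishna, \emph{Lifting torsion Galois representations}, Forum Math. Sigma 3 (2015).

\bibitem{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (I), (II)}, Invent. Math. 178 (2009).

\bibitem{Ki08} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem{Ki09} M. Kisin, \emph{Modularity of $2$-adic Barsotti--Tate representations}, Invent. Math. 178 (2009).

\bibitem{KMR} Z. Klagsbrun, B. Mazur and K. Rubin, \emph{Disparity in Selmer ranks of quadratic twists of elliptic curves}, Ann. of Math. 178 (2013).

\bibitem{Ko} M. Koike, \emph{On certain abelian varieties obtained from new forms of weight $2$ on $\Gamma_0(3^4)$ and $\Gamma_0(3^5)$}, Nagoya Math. J. 62 (1976).

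\bibitem{La} M. Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES 26 (1965).

\bibitem{Ma} T. Maeda, \emph{Noether's problem for $A_5$}, J. Algebra 125 (1989).

\bibitem{Mo} F. Momose, \emph{On the $\ell$-adic representations attached to modular forms}, J. Fac. Sci. Univ. Tokyo 28 (1981).

\bibitem{NSW} J. Neukirch, A. Schmidt and K. Wingberg, \emph{Cohomology of Number Fields}, second edition, Springer, 2008.

\bibitem{PR} B. Poonen and E. Rains, \emph{Random maximal isotropic subspaces and Selmer groups}, J. Amer. Math. Soc. 25 (2012).

\bibitem{Qu} J. Quer, \emph{$\Q$-curves and abelian varieties of $\GL_2$-type}, Proc. London Math. Soc. 81 (2000).

\bibitem{Ra} R. Ramakrishna, \emph{Infinitely ramified Galois representations}, Ann. of Math. 151 (2000).

\bibitem{Ri} K. Ribet, \emph{Twists of modular forms and endomorphisms of abelian varieties}, Math. Ann. 253 (1980).

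\bibitem{Sa} D. Saltman, \emph{Generic Galois extensions and problems in field theory}, Adv. Math. 43 (1982).

\bibitem{Tu} S.-N. Tung, \emph{On the modularity of $2$-adic potentially semi-stable deformations}, Math. Z. 298 (2021).
\end{thebibliography}

\end{document}
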